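\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{propn}[defn]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\Ham}{\operatorname{Ham}}

\title{Concave fillings with prescribed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $(M,\xi)$ be a closed contact manifold of dimension $2n-1\geq 3$.
A {\em concave filling} of $(M,\xi)$ is a compact symplectic manifold
$(X,\omega)$ with $\partial X=-M$, together with a primitive $\lambda$
of $\omega$ near $\partial X$ which defines $\xi$ and whose Liouville
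field points into $X$. Such a filling carries an almost complex
structure extending $\xi$. It also carries a class
$a=[\omega-d\lambda]\in H^2(X,M;\R)$, where $\lambda$ is extended
arbitrarily over $X$, and Stokes' theorem shows that $a^n>0$. We ask
whether there are any further constraints.

Building on Lisca and Mati\'c~\cite{LM}, Etnyre and Honda~\cite{EH}
showed that every contact $3$-manifold has a concave filling, and
Gay~\cite{Gay} constructed one with an explicit handle decomposition.
Later Eliashberg~\cite{El04} and Etnyre~\cite{Et} closed up weak
fillings in dimension four, and Etnyre, Min and Mukherjee~\cite{EMM}
obtained simply connected and, in many cases, exotic concave fillings.
Conway and Etnyre~\cite{CoEt} and Lazarev~\cite{Laz} proved existence
in all dimensions. In these results the manifold $X$ is an output of
the construction. Eliashberg and Murphy~\cite{EM} showed that for
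$n\geq3$ one can prescribe the topology of a cobordism with overtwisted
concave end, provided that its convex end is not empty, and they left
open whether this proviso is needed. We show that $a^n>0$ can take its
place. So for overtwisted manifolds the handlebody may be chosen in
advance.

\begin{thm}\label{T:Main}
Let $X$ be a compact connected $2n$-manifold with $\partial X=-M$. Let
$J$ be an almost complex structure on $X$ extending the contact
structure $\xi$, and let $a\in H^2(X,M;\R)$ satisfy $a^n>0$. Suppose
first that $n\geq3$.
\begin{enumerate}
\item If $\xi$ is overtwisted on some component, then $X$ is a concave
filling of $(M,\xi)$, in the class $a$ and the homotopy class of $J$.
\item For arbitrary $\xi$, the complement of an open ball in $X$ is a
concave filling, with the same data, of the disjoint union of $(M,\xi)$
and an overtwisted sphere.
\end{enumerate}
If $n=2$, both statements hold for $X\#k(S^2\times S^2)$, for some $k$,
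with $a$ extended by zero and with no claim about $J$.
\end{thm}

This follows from an extension theorem in which nothing is assumed
about the shape of the boundary.

\begin{thm}\label{T:Ext}
Let $X$ be a compact connected $2n$-manifold, $n\geq3$, possibly
closed. Let $\sigma$ be a closed $2$-form which is symplectic near
$\partial X$ and has $\int_X\sigma^n>0$. Let $J$ be an almost complex
structure, defined off one interior point $p$, and tamed by $\sigma$
near $\partial X$. Then the complement of an open ball about $p$ has a
symplectic form $\sigma+d\eta$, with $\eta=0$ near $\partial X$, which
is homotopic to $J$ rel $\partial X$ and is concave and overtwisted
along the new boundary sphere. If $n=2$, the same holds after copies of
$S^2\times S^2$, on which the symplectic class and $c_1$ vanish, are
summed in next to that sphere.
\end{thm}

In particular, on a closed almost complex manifold of dimension at
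least six, every real class $a$ with $a^n>0$ is represented by a
symplectic form with one conical singularity. The closest earlier
result is in~\cite{EM}. It gives such a form on the connected sum with
a closed symplectic manifold $(X',\omega')$, in the class $a+C[\omega']$
for large $C$. In dimension four there is a related theory of forms
vanishing along circles; see~\cite{GK}.

For general $\xi$ we cannot prescribe a nonsingular filling, but we can
control enough of its cohomology to answer Question~1.10
of~\cite{CoEt}.

\begin{thm}\label{T:Weak}
Every closed contact manifold $M$ of dimension at least five has a
concave filling $X$ for which $H^2(X;\R)\to H^2(M;\R)$ is onto. Every
weak filling of $M$, in the sense of~\cite{MNW}, embeds as a domain in
a closed symplectic manifold.
\end{thm}

One would most like part~1 of theorem~\ref{T:Main} for all $\xi$. For
$n=2$ this is false: take the standard $S^3$ and a punctured
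$\#3\CP^2$, and apply Taubes' theorem~\cite{Ta}. For $n\geq3$ it
contains the existence problem for symplectic forms on closed
manifolds, which we do not solve. In theorem~\ref{T:Ext} the ball
cannot be omitted, since overtwisted spheres have no exact fillings,
and the summands for $n=2$ cannot be omitted, by~\cite{MR}. Unlike the
forms in~\cite{Gay}, ours come from $h$-principles and are not explicit.

Several ingredients are borrowed. Commutators of Hamiltonian
diffeomorphisms were used to build caps in~\cite{El04}. Our twisting
over a torus is Bourgeois' construction~\cite{Bo}, whose relation to
weak fillings appears in~\cite{MNW}. The way we embed a punctured torus
is due to Guth and Polterovich~\cite{Gu}.

\section{Tools and the basic building block}

All manifolds are oriented, and contact structures are positive and
cooriented. A {\em Liouville cobordism} has a global primitive whose
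Liouville field enters along the bottom and exits along the top. We add
pieces of symplectizations to adjust contact forms, and we round
corners, without comment. In dimension four, a {\em neutral summand} is
a summand $S^2\times S^2$ on which $c_1$ and the symplectic class
vanish.

We keep track of formal data with stable complex structures. The map
$SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected, and the groups
$\pi_i(SO/U)$ for $i=1,\dots,5$ are $0,\Z,0,0,0$.

\begin{thm}[Eliashberg~\cite{El89}; Borman, Eliashberg and
Murphy~\cite{BEM}]\label{T:BEM}
Let $O\subset M$ be open and connected. An almost contact structure
which is contact near $M\setminus O$ is homotopic, rel $M\setminus O$,
to a contact structure overtwisted on $O$. A homotopy of almost contact
structures rel $M\setminus O$, between two contact structures
overtwisted on $O$, can be deformed with fixed ends to a path of
contact structures rel $M\setminus O$.
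\end{thm}

\begin{thm}[Eliashberg and Murphy~\cite{EM}]\label{T:EM}
Consider a connected almost complex cobordism of dimension $2n$ between
nonempty contact manifolds. Suppose the bottom is overtwisted on some
component and, if $n=2$, so is the top. Then it has a Liouville
structure inducing the given contact structures, in the given homotopy
class rel boundary.
\end{thm}

The next four lemmas put known constructions in the form we need.

\begin{lemma}\label{L:Local}
Given a Darboux ball in $(M,\xi)$, there is a Liouville cobordism with
top $(M,\xi)$ which is a piece of the symplectization away from the
ball, and whose bottom is overtwisted over the ball. Smoothly it is
$[0,1]\times M$, with one neutral summand if $n=2$.
\end{lemma}
\begin{proof}
We first find a cobordism of this smooth type from an overtwisted
sphere to the standard sphere. For $n\geq3$ use theorem~\ref{T:EM}. For
$n=2$ start with the negative Hopf band open book and attach two
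Weinstein handles along the core of the page, as in~\cite{Gay}. Upside
down, these handles are attached along a $0$-framed Hopf link with
rotation numbers $0$.

The Liouville flow expands volume, so almost every trajectory from the
bottom reaches the top. Delete a thin tube of such trajectories,
missing an overtwisted disk. What remains of the top is a compact
domain in the standard $\R^{2n-1}$, so it embeds in the given ball.
Splice the remaining cobordism into the symplectization of $M$ over
this domain.
\end{proof}

\begin{lemma}\label{L:Fill}
Let $V$ be a compact connected $2n$-manifold with nonempty contact
boundary, and let $j$ be a stable complex structure on $V$ extending
that of the boundary. Then $V$ minus an open ball, with one neutral
summand if $n=2$, is a Liouville cobordism from an overtwisted sphere
to $\partial V$ inducing $j$.
\end{lemma}
\begin{proof}
By lemma~\ref{L:Local} we may assume that $\partial V$ has an
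overtwisted component. Off a ball, $V$ is built from $\partial V$ with
cells of dimension less than $2n$, so there $j$ comes from an almost
complex structure. Now apply theorem~\ref{T:BEM} to the sphere, and
then theorem~\ref{T:EM}.
\end{proof}

\begin{lemma}\label{L:Handle}
Let $O$ be a connected open subset of $(M,\xi)$ containing
$N=S^{2n-3}\times D^2$. Let $W$ be $[0,1]\times M$ with
$D^{2n-2}\times D^2$ attached to the bottom along $N$, and let $j$ be a
stable complex structure on $W$ extending that of $\xi$. Then $W$, with
one neutral summand if $n=2$, is a Liouville cobordism with top
$(M,\xi)$ which induces $j$ and is a piece of the symplectization over
$M\setminus O$.
\end{lemma}
\begin{proof}
By lemma~\ref{L:Local} we may assume that $O$ contains an overtwisted
disk away from $N$. Regard $D^{2n-2}\times D^2$ as a Weinstein
$2$-handle with convex face $(N,\zeta)$. The handle is contractible, so
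on it $j$ is homotopic to the Weinstein structure. Restricting to $N$
gives a stable homotopy from $\xi$ to $\zeta$. It comes from a homotopy
of almost contact structures, because $N\times[0,1]$ has relative cells
of dimension at most $2n-2$. Extend this homotopy with support near
$N$. By theorem~\ref{T:BEM} and Gray's theorem it is realized by an
isotopy supported in $O$, after which $\xi|_N=\zeta$. Glue the handle
underneath $M$ along $N$.
\end{proof}

\begin{lemma}\label{L:Delete}
Let $\Lambda$ be a properly embedded arc in a symplectic $2n$-manifold,
with ends on the concave boundary. Alternatively, if $n\geq3$, let
$\Lambda$ be a properly embedded disk of area zero bounded by an
isotropic circle in the concave boundary. After a $C^0$-small isotopy,
a regular neighborhood of $\Lambda$ can be deleted so that this
boundary remains concave.
\end{lemma}
\begin{proof}
By Gromov's $h$-principle for subcritical isotropic
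embeddings~\cite[\S12.4]{EMi}, we can make $\Lambda$ isotropic and
tangent to the Liouville field near its boundary. For the disk, the
formal obstruction lies in $\pi_2(V_2(\R^{2n}),U(n)/U(n-2))=0$. Then
$\Lambda$ is the core of an embedded Weinstein handle~\cite{CE}, which
we delete together with a collar.
\end{proof}

In particular, several concave boundary spheres can always be merged
into one.

We now describe the new building block. Write
$\R^{2m}=\R^2\times\R^{2m-2}$ and $I=[-1,1]^{2m-2}$, and let
$D(\eps)\subset\R^2$ be the disk of radius $\eps$. The products of the
two coordinate axes of $\R^2$ with $I$ cross. A plug uncrosses them
inside a thin polydisk.

\begin{defn}\label{D:Plug}
Let $Q=D(\eps)\times[-R,R]^{2m-2}$, where $R>1$. A {\em plug of size
$(\eps,R)$} is an exact symplectic manifold $(P,d\lambda)$, obtained
from $\R^{2m}$ by replacing $Q$ with a compact piece, such that:
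\begin{enumerate}
\item $\lambda$ is the radial Liouville form outside $Q$, and
$\partial P$ is a sphere $K$ along which the Liouville field of
$\lambda$ points inward.
\item The union $\Sigma$ of $P$ and a ball $V$ attached along $K$ is
diffeomorphic to $\R^{2m}\#k(S^m\times S^m)$, by a map which is the
identity outside $Q$. Here $k=1$ if $m=1$, and $k=0$ if $m\geq3$. If
$m=2$, then $k$ is arbitrary and $c_1(P)=0$.
\item For some $w>0$, the {\em strips} $\R\times[-w,w]\times I$ and
$[-w,w]\times\R\times I$ have {\em disjoint} symplectic embeddings in
the interior of $P$ which agree with the inclusions outside $Q$.
\end{enumerate}
\end{defn}

\begin{propn}\label{P:Plug}
For each $m\geq1$ there is an $R$ such that plugs of dimension $2m$ and
size $(\eps,R)$ exist for all $\eps>0$.
\end{propn}

The point is that $R$ does not depend on $\eps$. We prove this in
section~\ref{S:Plugs}.

\section{How to assemble the fillings}

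Let $\beta$ be a $1$-form on $S=S^{2n-1}$ such that $d\beta$ has
maximal rank, and put $\vol(\beta)=\int_S\beta\wedge d\beta^{n-1}$. Say
that $(S,d\beta)$ {\em bounds} if it is the oriented outer boundary of
a symplectic manifold which is a ball with finitely many open balls
removed, and which is concave along the inner spheres. Neutral summands
are allowed if $n=2$. If $\beta$ is a contact form, then $(S,d\beta)$
bounds a piece of its symplectization.

A {\em flow box} is an embedding of $[0,1]\times O$ in $S$, with $O$ an
open $(2n-2)$-ball, on which $d\beta$ is pulled back from a symplectic
form $\omega_O$ on $O$. Let $\tau$ be the first coordinate, oriented so
that $d\tau\wedge\omega_O^{n-1}>0$. If $H$ is compactly supported
inside the box, then $d(\beta+H\,d\tau)$ has maximal rank, and its
characteristics cross the box with some holonomy $g\in\Ham_c(O)$. The
result is isomorphic to the sphere $S_g$ obtained by cutting
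$(S,d\beta)$ along a slice $\{\tau\}\times O$ and regluing by $g$.
Moreover
\begin{equation}\label{E:Cal}
\vol(\beta+H\,d\tau)-\vol(\beta)=n\int H\,d\tau\wedge\omega_O^{n-1}.
\end{equation}
We write $\Cal(g)$ for this number. Up to normalization it is the
Calabi homomorphism, and Banyaga~\cite{Ba} proved that its kernel is a
simple group.

\begin{lemma}\label{L:Reglue}
If $(S,d\beta)$ bounds and $\Cal(g)\geq0$, then $S_g$ bounds.
\end{lemma}
\begin{proof}
Near the flow box the filling has coordinates $(\tau,u,z)$, with
$u\leq0$ and $z\in O$, in which its form is $du\wedge d\tau+\omega_O$.
If $g$ comes from a function $H\geq0$, we simply attach the region
$\{0\leq u\leq H\}$. Regluings along successive slices compose, so it
remains to treat $g\in\ker\Cal$.

Take $R$ from proposition~\ref{P:Plug} with $m=n$. Consider the
commutators $[g_1,g_2]$ for which there is a conformally symplectic
embedding of $[-R,R]^{2n-2}$ in $O$ such that $g_1$ and $g_2$ are
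generated by Hamiltonians supported in the interior of the image of
$I$. They generate a nontrivial normal subgroup of $\ker\Cal$, and
hence all of it. So we may assume that $g$ is one such commutator.

In the $(\tau,u)$-rectangle draw two arcs which cross once, and whose
four ends alternate along $\{u=0\}$. Near the crossing choose Darboux
coordinates in which the arcs are the axes. For small $\eps$, a
rescaled plug of size $(\eps,R)$ fits into the filling at the crossing.
After it is inserted, the products of the two arcs with $I$ are
disjoint hypersurfaces with product neighborhoods. Cut along them and
reglue by $g_1$ and $g_2$, respectively. The result is symplectic. Its
diffeomorphism type is unchanged by the regluing, since each $g_i$ is
isotopic to the identity with compact support. Neutral summands remain
neutral, since their homology is carried by surfaces missing the
strips. A characteristic of the outer boundary crosses the four cuts in
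turn, and picks up the commutator.
\end{proof}

\begin{lemma}\label{L:Bounds}
If $\vol(\beta)>0$, then $(S,d\beta)$ bounds.
\end{lemma}
\begin{proof}
By theorem~\ref{T:BEM} there is a contact form $\beta_0$ with
$d\beta_0$ homotopic to $d\beta$ through $2$-forms of maximal rank.
Scale it so that $\vol(\beta_0)<\vol(\beta)$. McDuff~\cite{McD} proved
that such a homotopy between exact forms can be made through exact
forms of maximal rank; see also~\cite[\S10.4]{EMi}. This gives a path
$\beta_t$ from $\beta_0$ to $\beta_1=\beta$. Choose a smooth family of
flow boxes with bump functions $H_t\geq0$, and add $c(t)H_t\,d\tau$ to
$\beta_t$. By~\eqref{E:Cal} we can choose $c$, with $c(0)=c(1)=0$, so
that $\vol(\beta_t)$ is linear in $t$ with positive slope.

Fix $t_0$, and let $\ell(\eta)=n\int\eta\wedge d\beta_{t_0}^{n-1}$ be
the derivative of $\vol$ at $\beta_{t_0}$. Cover $S$ by the interiors
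of finitely many flow boxes, with a partition of unity $\chi_i$. Since
$\ell(\dot\beta_{t_0})>0$, we can write $\dot\beta_{t_0}=\sum\eta_i$
with $\eta_i$ supported inside the $i$th box and $\ell(\eta_i)>0$. To
see this, start with $\chi_i\dot\beta_{t_0}$ and transfer forms
supported in overlaps, using that $S$ is connected. For $t<t'$ near
$t_0$ we then have
\[ \beta_{t'}-\beta_t=(t'-t)\sum_i(\eta_i+\chi_i e), \]
where $e$ is $C^\infty$-small. Add these terms to $\beta_t$ one at a
time. Each step increases $\vol$, and is a small change supported
inside a flow box of the current form. The new characteristics still
cross that box. Their holonomy $g$ is symplectically isotopic to the
identity with compact support, so it is Hamiltonian because
$H^1_c(O)=0$. Thus each step replaces a sphere by some $S_g$ with
$\Cal(g)>0$. By lemma~\ref{L:Reglue}, if $(S,d\beta_t)$ bounds then so
does $(S,d\beta_{t'})$. Compactness of $[0,1]$ finishes the proof.
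\end{proof}

\begin{proof}[Proof of theorem~\ref{T:Ext}]
Choose a subpolyhedron of positive codimension which contains
$\partial X$ and whose complement is an open ball about $p$. Gromov's
$h$-principle~\cite[\S4.7, \S10.2]{EMi} gives, after a small isotopy of
this polyhedron, a $1$-form $\eta$ vanishing near $\partial X$ such
that $\sigma_1=\sigma+d\eta$ is symplectic near the polyhedron, and is
homotopic there to $J$ rel $\partial X$. Choose a closed ball $D$ in
the complement, so large that $\sigma_1$ is symplectic outside its
interior and $\int_{X\setminus D}\sigma_1^n<\int_X\sigma^n$. Write
$\sigma_1=d\beta$ on $D$. Then
\[ \vol(\beta|_{\partial D})=\int_D\sigma_1^n>0, \]
so $(\partial D,d\beta)$ bounds by lemma~\ref{L:Bounds}. Replace $D$ by
such a filling, using the uniqueness of symplectic neighborhoods of
hypersurfaces. Merge the inner spheres by lemma~\ref{L:Delete}, and
make the result overtwisted by lemma~\ref{L:Local}. Apart from neutral
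summands, we have only added a collar to the complement of $D$. So the
diffeomorphism type, the cohomology class and the homotopy class are as
claimed.
\end{proof}

\begin{proof}[Proof of theorem~\ref{T:Main}]
Let $\alpha$ be a contact form for $\xi$. Let $\lambda$ be $e^s\alpha$
near $M$, cut off within a collar, and let $\sigma_0$ represent $a$ and
vanish on that collar. For small $c>0$ the form
$\sigma=\sigma_0+c\,d\lambda$ has
\[ \int_X\sigma^n=a^n-c^n\int_M\alpha\wedge d\alpha^{n-1}>0. \]
Theorem~\ref{T:Ext} now gives part~2. Let $\zeta$ be the contact
structure on the sphere.

If $n\geq3$, the almost complex structure extends over the missing
ball, because $J$ does. If $n=2$ there is an integer obstruction. We
remove it by applying lemma~\ref{L:Fill} to the sphere, with $V$ a ball
summed with copies of $S^2\times S^2$. A summand with $c_1=(2,2t)$
changes the obstruction by the change in
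$(c_1^2-2\chi-3\,\mathrm{sign})/4$, which is $2t-1$. So the obstruction
can be made zero.

For part~1, join the sphere to an overtwisted component of $M$ by an
arc and apply lemma~\ref{L:Delete}. This does not change the relative
class. The resulting manifold is diffeomorphic to $X$, stabilized if
$n=2$, and it is a concave filling of $(M,\xi\#\zeta)$. The almost
complex structure extends over the deleted ball and tube, which gives a
homotopy of almost contact structures from $\xi\#\zeta$ to $\xi$. By
theorem~\ref{T:BEM} this homotopy is realized by an isotopy, and we
absorb the isotopy in a collar.
\end{proof}

\section{Construction of the plugs}\label{S:Plugs}

We prove proposition~\ref{P:Plug} by induction on $m$. It is enough to
treat small $\eps$.

For $m=1$, keep the exterior of $D(\eps)$ and a thin inner collar, and
attach two disjoint thin bands in place of the two diameters. This
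surface $P$ has genus one and one boundary circle $K$. The part
replacing $D(\eps)$ has area less than $\pi\eps^2$. Hence the radial
form extends to a primitive with $\int_K\lambda>0$, and we can make it
positive along $K$.

Now let $P$ be a plug of dimension $2m$ and size $(\eps,R)$. We build a
plug of dimension $2m+2$ and size $(C\eps,R')$, where $C$ is universal
and $R'$ depends only on $R$. The idea is to multiply $P$ by a large
punctured torus and then make the boundary concave.

Embed $\Sigma$ in $\R^{2m}\times(-1,1)\subset\R^{2m}\times D^2$ as the
standard hyperplane with $k$ unknotted handles added over $Q$. The
normal framing gives $\Sigma$ a stable complex structure $j$. On $P$
this is homotopic, rel the exterior of $Q$, to the structure determined
by $d\lambda$. Indeed, for $m=1$ there are only relative $1$-cells, for
$m=2$ both structures have $c_1=0$, and for $m\geq3$ the inserted piece
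is a collar.

\subsection*{Step 1: a punctured torus}

We fix the following once and for all. Take a horizontal disk in
$\R^2\times\{0\}\subset\R^3$ containing a neighborhood of the square
$[-1,1]^2$. Attach two interlaced bands to get an embedded punctured
torus $G$ whose vertical projection $\iota\colon G\to\R^2$ is an
immersion, with no band passing over or under the square. Give $G$ the
pulled-back area form. Let $\chi$ be the height function, scaled so
that distinct points with the same projection differ in height by at
least $1$. Let $\gamma_1,\gamma_2$ be simple closed curves which run
over the two bands, meet once and miss the square. By putting a curl in
the first band, arrange that $\iota(\gamma_1)$ encloses signed area
zero.

Choose a thin collar $\{-\rho_0\leq\rho\leq\rho_0\}$ of
$\partial G=\{\rho=-\rho_0\}$ with area form $d\rho\wedge d\theta$.
Collapsing $\{\rho\leq0\}$ to a point gives a closed torus $T$. By
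Moser's theorem we may regard $T$ as a flat square torus, with
$(\rho,\theta)$ as symplectic polar coordinates near the origin.

Let $(\tau,u)$ be coordinates on $\R^2$ and put
$G'=\{\rho\geq-\rho_0/2\}\subset G$. Define
$\Psi\colon D(2\eps)\times G'\to\R^2\times\R^2$ to be the time-one map
of the Hamiltonian $5\eps u\chi$, followed by $\mathrm{id}\times\iota$.
The time-one map preserves $u$ and $\chi$, shifts $\tau$ by
$\pm5\eps\chi$, and moves points of $G'$ by $O(\eps^2)$. Two distinct
points with the same image under $\Psi$ would have $\tau$-coordinates
differing by at least $5\eps$, which is impossible. So for small $\eps$
the map $\Psi$ is a symplectic embedding into $D(C\eps)\times[-C,C]^2$,
with $C$ universal. It is the identity over the square, and nothing
else is mapped over the square.

\subsection*{Step 2: making the boundary of $P\times T$ concave}

By Giroux~\cite{Gi}, we may assume that $\alpha=\lambda|_K$ is adapted
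to an open book on $K$, with angle function $\vartheta$. Following
Bourgeois~\cite{Bo}, put
$(\varphi_1,\varphi_2)=f\cdot(\cos\vartheta,\sin\vartheta)$. Here $f$
is a nondecreasing function of the radial coordinate about the binding,
equal to it near the binding and constant outside a thin tube. For
$m=1$ take $f=1$ and let $\vartheta$ be the angle on $K=S^1$. Define
functions $A_1,A_2$ on $K$ by
\begin{align*}
A_1\,\alpha\wedge d\alpha^{m-1}&=(m-1)\,\alpha\wedge d\alpha^{m-2}
 \wedge d\varphi_1\wedge d\varphi_2,\\
A_2\,\alpha\wedge d\alpha^{m-1}&=(\varphi_1d\varphi_2-\varphi_2d\varphi_1)
 \wedge d\alpha^{m-1}.
\end{align*}
Both are nonnegative. Also $A_1>0$ near the binding and $A_2>0$ off it.

Let $T^2=\R^2/\Z^2$ have coordinates $(x,y)$. Given a function $b(s)$
and a constant $\delta$, put $H_1=b\varphi_1$ and $H_2=-b\varphi_2$,
and consider on $\R\times K\times T^2$ the form
\[ \Omega=d(e^s\alpha+H_1\,dx+H_2\,dy)+\delta\,dx\wedge dy. \]
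A direct computation gives
\begin{equation}\label{E:Kappa}
\begin{gathered}
\Omega^{m+1}=(m+1)\,\kappa\,\bigl(d(e^s\alpha)\bigr)^m\wedge dx\wedge dy,\\
\kappa=\delta+e^{-s}(b^2A_1+bb'A_2).
\end{gathered}
\end{equation}
Where $\kappa>0$, the form $\Omega$ is symplectic, with symplectic
fibers over $T^2$. Deforming the horizontal distribution shows that its
almost complex structure is homotopic to the product one. Taking
$b=e^s$ and $\delta=0$ shows that $\alpha+\varphi_1dx-\varphi_2dy$ is a
contact form on $K\times T^2$.

Choose disks $D'\subset\operatorname{int}D''$ in $T^2$ missing the
origin, and a smaller ball $V_-\subset V$. Let $W$ be $V\times T^2$
with the interior of $V_-\times(T^2\setminus D')$ removed. This is a
collar on $K\times T^2$ with the handle $V_-\times D'$ attached below.
Apply lemma~\ref{L:Handle} with $O=K\times\operatorname{int}D''$ and
the product stable complex structure coming from $j$. We get a
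Liouville form $\lambda_W$ on $W$, with a neutral summand if $m=1$.

Let $\pi\colon W\to T^2$ be the projection, collapsing the summand. It
maps the bottom of $W$ off the center of $D'$. On the complement of
that center choose a primitive $\nu$ of $dx\wedge dy$, equal to
$\frac12(x\,dy-y\,dx)$ near the origin. Fix $\delta>0$ so small that
$d\lambda_W+\delta\pi^*(dx\wedge dy)$ is symplectic, and that the
bottom is concave for the primitive $\lambda_W+\delta\pi^*\nu$. Near
the top $\{s=0\}$ of $W$, and near the fiber over the origin, this form
is $\Omega$ with $b=e^s$.

Continue it over $[0,s_1]\times K\times T^2$ as $\Omega$. Choose $b$
nondecreasing and at most $2$ on $[0,s_1-1]$, and then decreasing to
zero before $s_1$, with $|b'|\leq4$ on the last interval.
By~\eqref{E:Kappa}, $\kappa>0$ for all large $s_1$. Multiply the whole
form by $e^{-s_1}$ and pass to the cover $\R^2/(N\Z)^2$ of $T^2$. We
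can choose large $s_1$ and $N$ so that the area $N^2\delta e^{-s_1}$ of
this cover equals the area of $T$. The result then glues to $P\times T$
along $K\times T$.

Call the union $(Y,\Omega)$. It contains $P\times T$ and has concave
boundary. Apart from neutral summands, it is the complement in
$\Sigma\times T$ of the product of $V_-$ with a multiply punctured
torus, and it has the product stable complex structure. We keep the
letters $\delta$, $H_i$ and $\kappa$ for the rescaled quantities.

\subsection*{Step 3: puncturing the torus}

Let $F\subset Y$ be the fiber over the origin. It is $P$ with a piece
of symplectization attached. Let $\lambda$ and $Z$ denote its Liouville
form and Liouville field, and extend the $H_i$ by zero over $P$. Near
$F$ the form $\Omega$ has the primitive
\[ \Theta=\lambda+H_1dx+H_2dy+\delta\nu
   -d\bigl(x(H_1-ZH_1)+y(H_2-ZH_2)\bigr). \]
The last term vanishes near $\partial Y$, where $ZH_i=H_i$. So there
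$\Theta$ agrees with the primitive already chosen. On $P\times T$, near
$F$, it is $\lambda+\rho\,d\theta$.

Along $F$ we have $\Theta=\imath_Z\Omega$, so the Liouville field
$Z_\Theta$ restricts to $Z$. Its $(x,y)$-component is therefore
$L\cdot(x,y)+O(x^2+y^2)$, for a matrix-valued function $L$ on $F$.
Taking the divergence with respect to~\eqref{E:Kappa} gives
$\operatorname{tr}L+Z\kappa/\kappa=1$. Adding $dq$ to $\Theta$, with
$q$ a quadratic form in $(x,y)$ whose coefficients are functions on
$F$, changes $L$ by an arbitrary traceless matrix. Use this to make $L$
scalar. No change is needed over $P$. If we cut $q$ off in a thin tube
about $F$, then the change in $\Theta$ is $C^0$-small, and $\partial Y$
stays concave. Extend $\rho$ along $F$ as $\rho=\kappa(x^2+y^2)/2$.
Then
\[ Z_\Theta\rho=\rho+O\bigl((x^2+y^2)^{3/2}\bigr), \]
so for small $r>0$ the field $Z_\Theta$ points out of the tube
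$\{\rho\leq r\}$.

Choose a star-shaped ball $\Delta\subset\R^{2m}$ containing $Q$ in its
interior and contained in $D(2\eps)\times[-R-1,R+1]^{2m-2}$. Remove
$\{\rho<r\}$ from $Y$, and attach the standard pieces
\[ (\R^{2m}\setminus\operatorname{int}\Delta)\times\{-r\leq\rho\leq r\}
\quad\text{and}\quad \R^{2m}\times\{-\rho_0\leq\rho\leq-r\}, \]
with the primitive $\lambda+\rho\,d\theta$, where $\lambda$ is the
radial form. The resulting manifold $Y'$ agrees with $\R^{2m}\times G$
outside $\Delta\times\{\rho\geq-r\}$. Its inner boundary is compact and
has four faces:
\begin{itemize}
\item what remains of $\partial Y$;
\item the part of $\{\rho=r\}$ lying over $\Delta$;
\item $\partial\Delta\times\{|\rho|\leq r\}$;
\item $\Delta\times\{\rho=-r\}$.
\end{itemize}
The Liouville field points into $Y'$ along each face, so the inner
boundary is concave.

We fill it as follows. Let $\Sigma_\Delta$ be the part of $\Sigma$
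replacing $\Delta$. Let $E$ be the exterior of $\Sigma_\Delta$ in
$\Delta\times D^2$, with the stable complex structure of
$\Delta\times D^2$. Its boundary is
\[ (\Sigma_\Delta\times S^1)\cup(\partial\Delta\times\text{annulus})
 \cup(\Delta\times S^1). \]
Identify the annulus with $\{|\rho|\leq r\}$, and form
\[ X_0=(\Sigma_\Delta\times\{\rho\geq r\})\cup E. \]
By the definition of $j$, the stable complex structures on the two
pieces match, and they are standard along $\partial X_0$. Apart from
neutral summands, $Y'$ lies in the manifold obtained from
$\R^{2m}\times G$ by substituting $X_0$ for
$\Delta\times\{\rho\geq-r\}$. Its complement is connected, being the
union of $E$ and the product of $V_-$ with a punctured torus. Apply
lemma~\ref{L:Fill} to this complement. The inner boundary is now a
single concave sphere.

Finally, use $\Psi$ and the identity of $\R^{2m-2}$ to embed
$\Delta\times\{\rho\geq-r\}$ in $\R^{2m+2}$, and substitute our
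manifold for the image. We get a symplectic manifold $P'$ which is
standard outside a polydisk $Q'$ of size $(C\eps,R')$, with $R'$
depending only on $R$. The products of the strips of $P$ with the
square lie in the untouched product region, and by step~1 they are
disjoint strips in $P'$. So condition~3 of definition~\ref{D:Plug}
holds.

\subsection*{Step 4: the topology of $P'$}

Let $\hat X$ be obtained from $S^{2m+2}$ by substituting $X_0$ for the
image of $\Delta\times\{\rho\geq-r\}$. Apart from neutral summands,
$P'$ is $\hat X$ minus a ball and the point at infinity. If $m\geq3$,
then $\Sigma_\Delta=\Delta$ and $\hat X$ is the standard sphere.

Suppose that $m\leq2$. Since $\Sigma$ is unknotted, $\pi_1(E)=\Z$ is
generated by the meridian, and $\pi_1(\Sigma_\Delta)$ dies in $E$. So
$\pi_1(X_0)$ is generated by $\pi_1(G)$, which comes from
$\partial X_0$. The complement $X_1$ of $X_0$ in $\hat X$ is the
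complement of a thickened graph in $S^{2m+2}$, and is simply connected.
Hence $\hat X$ is simply connected.

For $m=2$, Alexander duality gives $H_2(E)=H_2(X_1)=0$. In particular
$H_2(\Sigma_\Delta)$ dies in $E$. The maps
$H_1(\Sigma_\Delta\times S^1)\to H_1(E)$ and
$H_1(\partial X_0)\to H_1(X_0)$ are injective. So Mayer--Vietoris gives
$H_2(X_0)=0$, and then $H_2(\hat X)=0$.

In both cases $\chi(\Sigma_\Delta)=1+(-1)^m2k$ and
$\chi(E)=-(-1)^m2k$, so $\chi(\hat X)=2+(-1)^{m+1}4k$. It follows that
$H_{m+1}(\hat X)$ is free of rank $4k$. Let $c_1',\dots,c_{2k}'$ be
cycles in $P$ forming a basis of $H_m(\Sigma)$. The $4k$ classes
\begin{equation}\label{E:Basis}
c_i'\times\gamma_1,\qquad c_i'\times\gamma_2
\end{equation}
have unimodular intersection matrix, so they form a basis.

For $m=1$ these classes are Lagrangian tori in the product region, and
$c_1$ vanishes on them. All other summands are neutral. So the
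symplectic form on $P'$ is exact, $c_1(P')=0$, and the intersection
form is even with signature zero. By Wall~\cite{Wa}, a closed simply
connected $4$-manifold with such a form becomes a connected sum of
copies of $S^2\times S^2$ after stabilization. We add the necessary
neutral summands at the concave sphere, using lemma~\ref{L:Local}
repeatedly. This gives condition~2 of definition~\ref{D:Plug} for
$m=1$. We have already seen it for $m\geq3$.

\subsection*{Step 5: surgery when $m=2$}

Here we must kill $H_3(\hat X)$. Represent the $c_i'$ by maps of
$2$-spheres into the interior of the part of $P$ replacing $Q$. On
these spheres $d\lambda$ is exact and $TP$ is trivial as a complex
bundle, as is $TS^2\otimes\mathbb{C}$. By the Gromov--Lees
theorem~\cite{EMi}, the maps are therefore homotopic to Lagrangian
immersions. We may assume that their union has only transverse double
points. It then has a plumbing neighborhood $U$ which is a Liouville
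domain, for some primitive of its own.

Thicken $\gamma_1$ to an annulus $[-\mu,\mu]\times\gamma_1$ missing the
square. Then $\mathcal U=U\times[-\mu,\mu]\times\gamma_1$ is a
Liouville domain in the product region of $P'$, and it misses the
strips. In the boundary of each component of $\mathcal U$ choose an
isotropic circle $\{z\}\times\{0\}\times\gamma_1$, with
$z\in\partial U$.

Each such circle bounds a chain of area zero. To see this, move $z$
along a path in $P$ to a point with $u=0$ whose $\R^{2m-2}$-coordinate
is large. This sweeps out an isotropic annulus. The image under $\Psi$
of the final circle lies in $\{u=0\}$ and projects to
$\iota(\gamma_1)$, so it bounds a chain of area zero in the standard
region. Since $H_2(P')=0$, every disk bounded by our circle has area
zero.

The spine of $\mathcal U$ has codimension three, and the strips are
thickened arcs. By general position our circles bound disjoint embedded
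disks within the part of $P'$ replacing $Q'$, outside $\mathcal U$ and
missing the strips. Apply lemma~\ref{L:Delete} to the complement of
$\mathcal U$. This enlarges $\mathcal U$ by $2$-handles to a domain
$\mathcal U'$ with convex boundary.

In the $5$-manifold $U\times[-\mu,\mu]$ the immersed spheres can be
perturbed to disjoint embedded spheres $S_i$. The circle factor of
$S_i\times\gamma_1$ is null-homotopic in $\mathcal U'$. By general
position it bounds a disk, and these disks are embedded, disjoint, and
meet the $S_i\times\gamma_1$ only along their boundaries. The $2$-frame
tangent to $S_i$ extends normally over the disk, because
$\pi_1(V_2(\R^4))=0$. Compressing along the disks gives disjoint
embedded $3$-spheres in $\mathcal U'$ representing the classes
$c_i'\times\gamma_1$.

Their normal bundles are trivial, so we may do surgery on them. Their
classes form half of the basis~\eqref{E:Basis} and pair unimodularly
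with the other half. The surgery therefore turns $\hat X$ into a
homotopy $6$-sphere, which is diffeomorphic to $S^6$. The stable
complex structure extends over the surgery, since
$\pi_3(SO/U)=\pi_5(SO/U)=0$. Apply lemma~\ref{L:Fill} to each component
of the surgered $\mathcal U'$, and glue the results in place of
$\mathcal U'$. Merge the concave spheres along arcs missing the strips.
Condition~2 now holds for $m=2$ as well.

In every case the symplectic form on $P'$ is exact, and spheres of
dimension $2m+1$ have $H^1=0$. After enlarging $Q'$ slightly, we can
thus choose a global primitive which is radial outside $Q'$ and is the
given Liouville form near the concave sphere. This is condition~1, and
the proof of proposition~\ref{P:Plug} is complete. \qed

\section{Weak fillings}

The proof of theorem~\ref{T:Weak} is independent of the plugs. It
follows~\cite{LM}, \cite{BCS}, \cite{CoEt} and~\cite{Laz}, carrying the
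classes in $H^2$ along at each stage.

\begin{lemma}\label{L:Stein}
The boundary of a connected Stein domain $V$ has a concave filling $X$
such that $H^2(V\cup X;\R)\to H^2(V;\R)$ is onto.
\end{lemma}
\begin{proof}
Write $V=\{\phi\leq0\}$ with $\phi$ strictly plurisubharmonic, and let
$V'=\{\phi\leq\eps\}$ for small $\eps$. Line bundles on Stein manifolds
are holomorphic and globally generated. So there is a holomorphic map
$f$ from a neighborhood of $V'$ to a product of projective spaces which
is onto on $H^2$. By Stout's theorem~\cite[Theorem~1.6]{DLS}, a
neighborhood of $V'$ is a Runge domain in an affine manifold $A$.
By~\cite[Theorem~1.1]{DLS} we can approximate $f$ near $V'$ by a map
whose graph lies in an algebraic variety of dimension $\dim A$.

Let $A'$ be the normalization of $A$ in the function field of this
variety. Then $A'$ is affine, $V'$ lifts to its smooth locus, and $f$
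is a rational map on $A'$ which is regular near $V'$.

Since $V$ is polynomially convex in $A$, we can find polynomials $p_i$,
one of them a nonzero constant, such that $\psi=\log\sum|p_i|^2$
satisfies $\psi<\phi-1$ on $V$ and $\psi>\phi+1$ on $\partial V'$. Blow
up a projective closure of $A'$, away from $V'$, to get a smooth
projective variety $Y$ on which $f$ and $[p_i]$ are regular. Then
$H^2(Y;\R)\to H^2(V;\R)$ is onto.

Take the regularized maximum of $\phi$ and $\psi$ on $V'$, and take
$\psi$ elsewhere. Applying $dd^c$ gives a smooth closed semipositive
$(1,1)$-form on $Y$ which equals $dd^c\phi$ on $V$. The variety $Y$
also has a K\"ahler form which is exact on $V$, in the hyperplane class
minus small multiples of the exceptional divisors. Adding a small
multiple of it gives a K\"ahler form for which $\partial V$ is convex,
with the same contact structure up to isotopy. Let $X$ be the
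complement of the interior of $V$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{T:Weak}]
We may assume that $M$ is connected, of dimension $2n-1$. Choose
integral classes $x_1,\dots,x_l$ spanning $H^2(M;\R)$. Together with
$\xi$ they define a $B$-structure on $M$, where
$B=BU\times(\CP^\infty)^l$. Surgery below the middle
dimension~\cite[Proposition~4]{Kr} gives a $B$-cobordism $W$, with
handles of index less than $n$, from $M$ to a manifold $M'$ for which
$M'\to B$ is $(n-1)$-connected. The complex bordism of $(\CP^\infty)^l$
vanishes in odd degrees, so $M'$ bounds a $B$-manifold $V$. By surgery
we may assume that $V\to B$ is $n$-connected. Then $(V,M')$ is
$(n-1)$-connected, and by a theorem of Wall $V$ has a handle
decomposition with indices at most $n$; see~\cite[\S2]{BCS}.

The stable structures on $W$ and $V$ come from almost complex
structures, the first extending $\xi$. The two resulting almost contact
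structures on $M'$ are stably homotopic. So they differ by an element
of the cyclic kernel of
$\pi_{2n-1}(SO(2n)/U(n))\to\pi_{2n-1}(SO/U)$. Summing with a stably
parallelized $S^n\times S^n$ changes a boundary structure by a fixed
generator of this kernel. Doing this repeatedly to either $W$ or $V$,
we make the two structures homotopic. By Eliashberg's existence
theorem~\cite{CE}, $W$ is a Weinstein cobordism from $(M,\xi)$ to some
$(M',\xi_1)$, and $V$ is a Weinstein filling of some $(M',\xi_2)$.

By~\cite{CMP} there are smoothly trivial Weinstein cobordisms from one
overtwisted structure on $M'$ to $\xi_1$ and to $\xi_2$. Lazarev's
stacking theorem~\cite{Laz} says that two such cobordisms become
Weinstein homotopic after smoothly trivial Weinstein cobordisms are
added on top. Add these to $W$ and $V$. Their convex boundaries are
then identified by a contactomorphism homotopic to the identity of
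$M'$. The domain $V$ can be deformed to a Stein domain~\cite{CE}. Let
$X$ be the union of $W$ and the concave filling from
lemma~\ref{L:Stein}. The classes $x_i$ extend compatibly over $W$ and
$V$, and hence over $X$. This proves the first statement.

Now take a weak filling of $M$ with form $\omega$, and let $\alpha$ be
the contact form induced by $(X,\omega_X)$. Let $\Omega$ be a closed
$2$-form on $M$ cohomologous to $\omega|_M$. By~\cite[\S2]{MNW}, for
all large $c$ we can attach a collar to the filling so that its form
near the new boundary $\{t=c\}$ is $\Omega+d(t\alpha)$. Extend $\Omega$
to a closed form on $X$ which is pulled back from $M$ on a collar. For
large $c$ the form $c\,\omega_X+\Omega$ is symplectic on $X$, and it
glues to the enlarged filling.
\end{proof}

\end{document}
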